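\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{applemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A^1}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\rd}{\mathrm d}
\newcommand{\Hpar}{H^1_{\mathrm{par}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
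\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Hodge structures on rigid irregular connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simpson proved that rigid local systems underlie complex variations of Hodge structure, and Sabbah obtained an analogue for irregular connections on the projective line. We prove the irregular analogue in every dimension. An irreducible cohomologically rigid connection with real exponents and finite determinant is the exponential twist of a polarizable Hodge module, and so carries an irregular Hodge filtration. When the exponents are rational, the local system underlying this Hodge module is again cohomologically rigid, and it is quasi-unipotent with finite determinant. Hence Simpson's motivicity conjecture implies its irregular analogue. It also implies, for simple modules, Kontsevich's conjecture on holonomic $\cD$-modules without self-extensions.
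\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $U$ be a smooth complex quasi-projective variety. A rigid irreducible local system on $U$, with finite determinant and quasi-unipotent monodromy at infinity, underlies a polarizable complex variation of Hodge structure. This is due to Simpson \cite{Sim92} when $U$ is projective and to Mochizuki \cite{Moc06} in general. Simpson conjectured that such a local system is of geometric origin. Katz \cite{Kat96} proved this on open subsets of $\PP^1$. In any dimension, Esnault and Groechenig \cite{EG18} proved that it is integral if it is cohomologically rigid.

Connections with irregular singularities can be rigid too, as the Airy and confluent hypergeometric equations show. For them the place of variations of Hodge structure is taken by the exponential twists $\pi_+(N\otimes\cE^s)$, where $N$ is a Hodge module on $U\times\Af_s$ and $\pi$ is the projection to $U$ (see \cite{KS11,Moc21}). These objects carry an irregular Hodge filtration, with the $E_1$-degeneration property \cite{ESY17,SY15,Sab18}.

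On the projective line, Sabbah has shown that a rigid irreducible connection with real exponents underlies an irregular Hodge module \cite[Th.\,0.7]{Sab18}, and that it is of exponential-geometric origin if its exponents are rational \cite{Sab22}. These results rest on the algorithm of Deligne and Arinkin \cite{Ari10} (see also \cite{BE04}, and \cite{Ham26} for rigid twistor $\cD$-modules on the line). No such algorithm is available in higher dimension. There, Kontsevich has conjectured that every holonomic $\cD$-module $M$ with $\Ext^1(M,M)=0$ is of extended motivic-exponential type \cite[Conj.\,6]{Kon09}.

This leaves two problems in dimension greater than one. Does Simpson's theorem hold for irregular connections? Does their conjectural geometric origin require anything beyond Simpson's conjecture? We settle both for cohomologically rigid connections. Theorem \ref{th:Hodge} produces the Hodge module $N$. Theorem \ref{th:rigid} shows that $N$ satisfies the hypotheses of Simpson's conjecture when the exponents are rational. Theorem \ref{th:Kontsevich} shows that both results apply to every simple holonomic module without self-extensions.

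Simpson's argument is that a rigid object is fixed by the action $\theta\mapsto t\theta$ on Higgs fields. An irregular connection is never fixed by this action, since its exponential factors are multiplied by $t$. We show instead that its orbit under the circle lies in an algebraic connection on $U\times\Gm$, on which the circle acts by rotating~$\Gm$. The Fourier transform in the $\Gm$-direction absorbs the rotation, so it is a true fixed point. Rescaling families of this kind were introduced by Hertling and Sevenheck \cite{HS07} and are the basis of \cite{Sab18,Moc21}. Here the family has to be constructed, and we obtain it by counting fields of definition.

Let us indicate the limits of these results.

$\bullet$ As in \cite{EG18}, rigidity means cohomological rigidity. Non-reduced isolated points of moduli spaces are not treated.

$\bullet$ The three theorems are unconditional. Corollary \ref{cor:motivic}, on geometric origin, assumes Simpson's conjecture, and covers Kontsevich's conjecture only for simple modules.

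\section{Rigid connections and exponential twists of Hodge modules}

\subsection{Setup and notation}\label{subsec:setup}
Varieties are complex and quasi-projective, and $U$ is smooth and connected. A \emph{connection} on $U$ is an algebraic vector bundle with an integrable connection, with no condition at infinity. We set $\cE^g=(\cO_U,\rd+\rd g)$ for $g\in\cO(U)$. A \emph{compactification} is an open embedding $j:U\hookrightarrow X$, with $X$ smooth and projective and $D=X\setminus U$ a simple normal crossing divisor. We write $H^i$ for de Rham cohomology, the de Rham complex starting in degree $0$. A simple holonomic $\cD$-module is the minimal extension of an irreducible connection on a smooth locally closed subvariety, which we call its \emph{generic part}.

A \emph{branch} of $U$ is the formal punctured neighbourhood of a point at infinity on a smooth curve mapping to $U$. By the Levelt--Turrittin theorem, the pull-back of a connection $E$ to a branch becomes, after ramification, a direct sum of connections
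\begin{equation}\label{eq:LT}
\rd+\rd\fa+A\,\rd z/z,
\end{equation}
where $\fa\in z^{-1}\CC[z^{-1}]$ and $A$ is a constant matrix in Jordan form. The $\fa$ are the \emph{exponential factors}, and the eigenvalues of the $A$ are the \emph{exponents}. Let $\mathrm{Exp}(E)\subset\CC$ be the $\QQ$-span of $1$ and of the exponents along all branches.

By theorems of Kedlaya and Mochizuki \cite{Ked11,Moc11}, $E$ has a good formal structure on some compactification, which we then call \emph{good} for $E$. The space $\mathrm{Exp}(E)$ is spanned by $1$ and the finitely many exponents along its boundary components. We say that $E$ has \emph{real} (resp.\ \emph{rational}) exponents if $\mathrm{Exp}(E)\subset\RR$ (resp.\ $\mathrm{Exp}(E)=\QQ$). For a semisimple holonomic module, these terms refer to the generic parts of its summands.

For a semisimple connection $F$ we set $\Hpar(U,F)=H^1(X,j_{!*}F)$. The following lemma is standard, and its proof is recalled in Appendix \ref{app:par}.

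\begin{lemma}\label{lem:par}
The map $\Hpar(U,F)\to H^1(U,F)$ is injective. Its image, whose elements are called \emph{parabolic}, contains every class which vanishes on all branches. The space $\Hpar(U,F)$ does not depend on $X$ and is unchanged when $U$ is shrunk.
\end{lemma}

Let $E$ be irreducible of rank $r$, with differential Galois group $G\subset\mathrm{GL}_r$. The group $G$ is reductive, so the connection $\ad^0E$ attached to $\operatorname{Lie}(G)\cap\mathfrak{sl}_r$ is a direct summand of the connection $\End^0E$ of trace-free endomorphisms. We say that $E$ is \emph{cohomologically rigid} if $\Hpar(U,\End^0E)=0$.

\subsection{The Hodge module of a rigid connection}
We will assume that
\begin{equation}\label{eq:det}
\det E\simeq\Lambda\otimes\cE^g,\quad\text{with $g\in\cO(U)$ and $\Lambda$ regular with unitary monodromy.}
\end{equation}
This holds if $\det E$ has finite order.

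\begin{remark}\label{rem:det}
If $H^1(X,\CC)=0$ and $E$ has real exponents, then \eqref{eq:det} is automatic, and $\Lambda$ has finite order if the exponents are rational. Indeed, $\det E$ is locally given on $X$ by the sum of a logarithmic form and a form $\rd\fa$. The functions $\fa$ define a section of $\cO_X(*D)/\cO_X$, which lifts to some $g\in\cO(U)$ because $H^1(X,\cO_X)=0$. Then $\det E\otimes\cE^{-g}$ is regular. Finally, the loops around $D$ generate a subgroup of finite index of $H_1(U,\ZZ)$.
\end{remark}

Let $\pi:U\times\Af_s\to U$ be the projection. Hodge modules are complex, as in \cite{Sab18,SS}. The simple polarizable ones are the minimal extensions of irreducible polarizable complex variations of Hodge structure.

\begin{theorem}\label{th:Hodge}
Let $E$ be an irreducible connection on $U$ with real exponents, satisfying \eqref{eq:det}. Assume that $E$ is cohomologically rigid or, more generally, that $\Hpar(U,\ad^0E)=0$. Then there is a simple regular holonomic module $N$ on $U\times\Af_s$, underlying a polarizable Hodge module, such that
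\[
E\simeq\pi_+(N\otimes\cE^s).
\]
\end{theorem}

The weaker hypothesis asks only for rigidity inside the Galois group. The proof is completed in \S\ref{subsec:proofHodge}.

\begin{corollary}
Under these assumptions, $j_+E$ underlies an irregular mixed Hodge module on $X$. It has a good filtration $F^{\mathrm{irr}}_\bullet$ indexed by $\RR$ such that, for each $\alpha\in[0,1)$, the spectral sequence of $F^{\mathrm{irr}}_{\alpha+\bullet}\DR(j_+E)$, which abuts to $H^*(U,E)$, degenerates at~$E_1$.
\end{corollary}

\begin{proof}
The direct image of $N$ on $X\times\PP^1$ underlies a mixed Hodge module, and $j_+E$ is the projective push-forward of its twist by $\cE^s$. Such push-forwards have the stated properties by \cite[Ths.\,0.2 and 0.3]{Sab18}, which extend \cite{ESY17,SY15}.
\end{proof}

\subsection{Rigidity of the Hodge module}
The next two theorems are proved in \S\ref{sec:deformations}.

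\begin{theorem}\label{th:rigid}
Let $E$ be irreducible and cohomologically rigid, with rational exponents. Assume that \eqref{eq:det} holds with $\Lambda$ of finite order. Then $N$ can be chosen in Theorem \ref{th:Hodge} so that its generic part is cohomologically rigid, with finite determinant and quasi-unipotent monodromy at infinity.
\end{theorem}

\begin{theorem}\label{th:Kontsevich}
Let $M$ be a simple holonomic $\cD$-module on a smooth variety, with $\Ext^1(M,M)=0$. Then the generic part of $M$ satisfies all the hypotheses of Theorem~\ref{th:rigid}.
\end{theorem}

\subsection{Relation with the conjectures of Simpson and Kontsevich}
We say that $E$ is \emph{of exponential-geometric origin} if, on a dense open set, it is a subquotient of $\mathcal H^if_+\cE^\varphi$ for some smooth $Z$, some $f:Z\to U$ and some $\varphi\in\cO(Z)$. The class of \emph{extended motivic-exponential} modules of \cite{Kon09} is the smallest one containing the $\cE^\varphi$ and stable under extensions, subquotients, direct images and inverse images. We use the following case of Simpson's conjecture.
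\begin{itemize}
\item[$(\mathrm S_d)$] On a smooth variety of dimension at most $d$, every irreducible cohomologically rigid local system with finite determinant and quasi-unipotent monodromy at infinity is, on a dense open set, a subquotient of $R^ih_*\CC$ for some smooth projective morphism $h$.
\end{itemize}

\begin{corollary}\label{cor:motivic}
Assume $(\mathrm S_{n+1})$.
\begin{enumerate}
\item If $\dim U\leq n$, every $E$ as in Theorem \ref{th:rigid} is of exponential-geometric origin.
\item Every simple holonomic module $M$ with $\Ext^1(M,M)=0$, whose support has dimension at most $n$, is of extended motivic-exponential type.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $L$ be the generic part of $N$, defined on $\iota:V\hookrightarrow U\times\Af$. After shrinking~$V$, we can assume that $V$ is affine and that $L$ is a subquotient of $\mathcal H^ih_+\cO_Z$, with $h:Z\to V$ smooth and projective. Then $N\subset\iota_+L$ is a subquotient of $\mathcal H^i(\iota h)_+\cO_Z$.

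The Fourier transform of a regular holonomic module on the line is smooth away from the origin. Hence, at the generic point of $U$, the functor $\pi_+(\,\cdot\otimes\cE^s)$ is exact on regular holonomic modules. Writing $\iota h=(f,\varphi)$, we find that $E$ is generically a subquotient of $\mathcal H^if_+\cE^\varphi$. This proves (1). Since $M$ embeds in the direct image of its generic part, (2) follows from (1) and Theorem \ref{th:Kontsevich}.
\end{proof}

\section{Preliminaries on the circle action}

\subsection{Wild harmonic bundles}\label{subsec:wild}
We use the following results of Mochizuki \cite{Moc11}; see in particular Theorems 16.2.4, 18.1.1, 19.1.3 and 19.4.1 there.

\begin{itemize}
\item[(W1)] A wild harmonic bundle $(H,\overline\partial,\theta,h)$ on $U$ determines a connection on $U$ with flat bundle $(H,\nabla_h+\theta+\theta^\dagger)$, namely the fibre at $\lambda=1$ of the family denoted by $\mathcal{QE}$ in \cite{Moc11}. This construction commutes with tensor products, duals and inverse images. Along a suitably ramified branch, the eigenvalues of $\theta$ have the form $\rd\fa+(\alpha+o(1))\rd z/z$. The exponential factors of the connection are these $\fa$. Its exponents are the numbers $\alpha-\overline\alpha-a$, where the $a\in\RR$ are the corresponding parabolic weights of $h$.

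\item[(W2)] Call the harmonic bundle \emph{imaginary} if all the residues $\alpha$ lie in $i\RR$. Then (W1) gives an equivalence from imaginary harmonic bundles, with morphisms commuting with $\nabla_h,\theta,\theta^\dagger$, to semisimple connections. The imaginary harmonic metric of an irreducible connection is unique up to a constant.

\item[(W3)] A harmonic bundle with all $\alpha=0$, on a smooth locally closed subvariety, extends uniquely to a polarizable pure twistor $\cD$-module with strict support. Its fibre at $\lambda=1$ is the minimal extension of the connection. Direct sums of these twistor modules are stable under the cohomological direct images by projective morphisms, and these commute with taking the fibre at any $\lambda\neq0$.
\end{itemize}

A semisimple connection $F$ thus has real exponents if and only if all the residues $\alpha$ of its imaginary harmonic bundle vanish. In that case, for $t\in S^1$, we let $\rho_tF$ be the connection attached to $(H,\overline\partial,t\theta,h)$. This is an action of $S^1$, by tensor autoequivalences, on semisimple connections with real exponents. It commutes with inverse images, multiplies exponential factors by $t$ and preserves $\mathrm{Exp}(F)$. It fixes regular unitary connections, and $\rho_t\cE^g=\cE^{tg}$.

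\subsection{Behaviour under direct images}
We extend $\rho_t$ to semisimple holonomic modules with real exponents by applying it to generic parts. Replacing $\theta$ by $t\theta$ amounts to rotating the twistor parameter, so $\rho_tM$ is the fibre at $\lambda=t^{-1}$ of the twistor module of $M$. Hence (W3) gives:

\begin{proposition}\label{prop:push}
Let $M$ be semisimple with real exponents and let $f$ be projective. Then $\mathcal H^if_+M$ is semisimple with real exponents, and $\rho_t\mathcal H^if_+M\simeq\mathcal H^if_+\rho_tM$. In particular, $\dim\Hpar(U,\rho_tF)$ does not depend on $t$.\qed
\end{proposition}

\subsection{Behaviour under the partial Fourier transformation}
Let $p$ and $q$ be the projections from $U\times\Af_\tau\times\Af_s$ to $U\times\Af_\tau$ and $U\times\Af_s$. The functor
\[
\Phi(P)=q_+(p^*P\otimes\cE^{-\tau s})
\]
is an equivalence between the abelian categories of holonomic modules, whose inverse has kernel $\cE^{\tau s}$. For $c\in\CC^*$, we denote by $\mu_c$ the multiplication by $c$ on the second factor of $U\times\Af$ or $U\times\Gm$.

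\begin{lemma}\label{lem:Fourier}
Let $P$ be simple with real exponents. Then $\Phi(P)$ has real exponents, and $\rho_t\Phi(P)\simeq\Phi(P)$ if and only if $\rho_tP\simeq\mu_t^*P$.
\end{lemma}

\begin{proof}
The module $K=p^*P\otimes\cE^{-\tau s}$ is simple with real exponents. Let $J$ be the inclusion into $U\times\PP^1\times\Af_s$. We claim that
\begin{equation}\label{eq:clean}
J_+K=J_{!*}K.
\end{equation}
It suffices to show that a quotient $Q$ of $J_+K$ supported on $\tau=\infty$ is zero. Let $v$ be a section of $P$ near $\tau=\infty$. For large $l$, the section $\tau^{-l}v$ maps to zero in $Q$, and so does $v=(-\partial_s)^l(\tau^{-l}v)$. Such sections generate $J_+K$, whence the claim.

We can now apply Proposition \ref{prop:push} to the projection along $\PP^1$. It gives the first assertion, and
\[
\rho_t\Phi(P)\simeq q_+(p^*\rho_tP\otimes\cE^{-t\tau s})\simeq\Phi(\mu_{1/t}^*\rho_tP).
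\]
The second assertion follows because $\Phi$ is an equivalence.
\end{proof}

\subsection{Exponents in a family}
Let $C$ be a smooth connected curve. For a connection $\cM$ on $U\times C$, we denote by $\cM_c$ its restriction to $U\times\{c\}$. ``Very general'' means outside a countable set.

\begin{lemma}\label{lem:real}
Assume that $\det\cM$ is regular and unitary, and that the very general $\cM_c$ is irreducible with real exponents. Then $\cM$ is irreducible with real exponents.
\end{lemma}

\begin{proof}
Irreducibility is clear. Let $(\theta,h)$ be the imaginary harmonic structure of~$\cM$. Then $\operatorname{tr}\theta=0$ and $\det h$ is flat. For $t\in S^1$, let $\cM^t$ be the connection attached by (W1) to $(t\theta,h)$, which is not yet known to be imaginary. We have $\det\cM^t=\det\cM$, and $\cM^t_c=\rho_t\cM_c$ for very general $c$. So $\cM^t$ is irreducible, and has an imaginary harmonic metric $h'$.

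On a very general fibre, $h$ and $h'$ are imaginary harmonic metrics of the same irreducible connection, hence are proportional. By continuity $h'=\varphi h$ for some function $\varphi$. Both determinants are flat, so $\varphi$ is constant. Thus $(t\theta,h)$ is imaginary. Each residue $\alpha$ of $\theta$ therefore satisfies $t\alpha\in i\RR$ for all $t\in S^1$, and so $\alpha=0$.
\end{proof}

\section{Construction of the Hodge module}\label{sec:construction}

In this section $E$ is as in Theorem \ref{th:Hodge}. Tensoring $E$ by $\cE^{-g/r}$ amounts to translating $s$ by $g/r$, so we assume that $\det E=\Lambda$. We set $E_t=\rho_tE$ for $t\in S^1$. Since $\rho_t$ is a tensor equivalence, $\ad^0E_t\simeq\rho_t\ad^0E$, and Proposition \ref{prop:push} gives
\begin{equation}\label{eq:rigidt}
\Hpar(U,\ad^0E_t)=0.
\end{equation}

\subsection{Fields of definition}
Fix a good compactification $X$ for $E$. Let $k\subset\CC$ be a countable algebraically closed field which contains $\mathrm{Exp}(E)$ and over which $X$, $D$ and $E$ are defined. A $k$-derivation $\delta$ of $\CC$ acts on $\cO_U=\cO_{U_k}\otimes_k\CC$ and on differential forms.

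\begin{lemma}\label{lem:horizontal}
Every $k$-derivation $\delta$ of $\CC$ lifts to an additive operator on $E_t$ which satisfies the Leibniz rule with respect to $\delta$ and commutes with the connection.
\end{lemma}

\begin{proof}
Extend scalars by
\begin{equation}\label{eq:eps}
\CC\to\CC[\varepsilon]/(\varepsilon^2),\qquad c\mapsto c+\varepsilon\delta(c).
\end{equation}
We obtain a first-order deformation of $E_t$. Its class $\kappa\in H^1(U,\End E_t)$ is the obstruction to the lifting. In a local frame, it is represented by the result of applying $\delta$ to the connection matrix.

The Galois group of $E_t$ is reductive, so we can take it to be defined over $k$. The deformation then comes from a deformation of the corresponding flat torsor. Moreover $\operatorname{tr}\kappa=0$, since $\det E_t=\Lambda$ is defined over $k$. Hence $\kappa\in H^1(U,\ad^0E_t)$.

A branch and its conjugate by \eqref{eq:eps} agree modulo $\varepsilon$, so the connection identifies the two pull-backs. The restriction of $\kappa$ to a branch is therefore computed by letting $\delta$ act on the coefficients in \eqref{eq:LT}. The matrices $A$ have entries in $k$, so we get the coboundary $\rd(\delta\fa)$ on each block. As ramification is injective on cohomology, $\kappa$~vanishes on all branches. By Lemma \ref{lem:par} and \eqref{eq:rigidt}, $\kappa=0$.
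\end{proof}

\begin{proposition}\label{prop:field}
The connection $E_t$ is defined over the algebraic closure of $k(t)$.
\end{proposition}

\begin{proof}
Let $K'\subset\CC$ be an algebraically closed field of definition of $E_t$ which contains $k(t)$ and has minimal transcendence degree over it. Suppose that this degree is positive. Choose an algebraically closed field $K$ with $k(t)\subset K\subset K'$ and $\operatorname{trdeg}(K'/K)=1$. Then $E_t$ comes from a vector bundle $\cV$ with a relative connection on $U\times S$, where $S$ is a smooth affine curve over $K$ with $K(S)\subset K'$.

After shrinking $S$, it has an \'etale coordinate $w$. The derivation $\partial_w$ extends to $\CC$, and the obstruction class in Lemma \ref{lem:horizontal} commutes with field extension. So, after shrinking $S$ again, $\partial_w$ lifts to an operator $\nabla_w$ on $\cV$ commuting with the relative connection.

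We first show that $\cV$ extends to a coherent sheaf $\cL$ on $X\times S$ stable under $\nabla_w$. Let $D_i$ be a component of $D$. Choose \'etale coordinates $(z,y)$ over $k$ near its generic point, with $D_i=\{z=0\}$. The completed local ring along $D_i\times S$ is $F[\![z]\!]$, where $F=K(D_i\times S)$, and $\partial_w$ acts on the coefficients. Apply the Levelt--Turrittin theorem to $\nabla_z$, after replacing $F$ by a finite extension and $z$ by a root. It gives
\[
\cV\otimes F(\!(z)\!)=\bigoplus_{\fa}W_\fa\otimes_FF(\!(z)\!).
\]
Here $W_\fa$ is the sum of the generalized eigenspaces of $z\nabla_z-z\partial_z\fa$, for eigenvalues in a fixed set of representatives of $k/\ZZ$. Each $\fa$ is $t$ times an exponential factor of~$E$, so its coefficients are algebraic over $K(D_i)$. Thus $\partial_w$ kills $\fa$ as well as the eigenvalues, and $\nabla_w$ preserves each $W_\fa$. It therefore preserves the lattice $\bigoplus W_\fa\otimes F[\![z]\!]$. We take for $\cL$ the subsheaf of $j_*\cV$ whose sections lie in this lattice along every $D_i$. It is the coherent reflexive extension determined by these lattices.

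Choose $s_0\in S(K)$, and translate $w$ so that $w(s_0)=0$. Parallel transport for $\nabla_w$ identifies the completion of $\cL$ along $X\times\{s_0\}$ with the constant family $\cL_{s_0}$, compatibly with the relative connections over $U$. Since $X$ is projective, this isomorphism is algebraic over $K[\![w]\!]$, by the theorem on formal functions. So $\cV$ and the constant family $\cV_{s_0}$ become isomorphic over $K(\!(w)\!)$.

Horizontal homomorphisms commute with field extension. Hence there is a nonzero morphism $E_t\to\cV_{s_0}\otimes_K\CC$, and it is an isomorphism because $E_t$ is irreducible. This contradicts the minimality of $K'$.
\end{proof}

\subsection{The rescaling family}

\begin{definition}
A \emph{family} is a triple $(C,\tau,\cM)$, where $C$ is a smooth connected curve, $\tau:C\to\Gm$ is non-constant, and $\cM$ is a connection on $U\times C$ such that
\begin{itemize}
\item $\det\cM\simeq\Lambda\boxtimes\cO_C$,
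\item the very general $\cM_c$ is irreducible, with exponents in $\mathrm{Exp}(E)$.
\end{itemize}
It \emph{passes through} $t\in S^1$ if $\cM_c\simeq E_t$ for some $c$ with $\tau(c)=t$. It is \emph{adapted} if it passes through uncountably many $t$.
\end{definition}

Let $\Omega$ be an algebraic closure of $\CC(\tau)$. The generic fibre of a family gives a connection on $U_\Omega$ with only scalar endomorphisms, whose isomorphism class is well defined up to $\Gal(\Omega/\CC(\tau))$. Two families are \emph{equivalent} if they give the same orbit. This happens if and only if
\begin{equation}\label{eq:equiv}
\cM_c\simeq\cM'_{c'}\quad\text{for uncountably many }(c,c')\in C\times_{\Gm}C'.
\end{equation}
Indeed, an isomorphism of generic fibres spreads out over a dense open set of a component of the fibre product. Conversely, among uncountably many points, one is generic over a countable field of definition of both families. In particular, a family equivalent to an adapted one is adapted.

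By Lemma \ref{lem:real}, $\rho_t\cM$ is defined for every family. We set
\[
T_t(C,\tau,\cM)=(C,t\tau,\rho_t\cM).
\]
Since $(\rho_t\cM)_c=\rho_t(\cM_c)$, this preserves adapted families and, by \eqref{eq:equiv}, equivalence. So $S^1$ acts on the set $\Sigma$ of equivalence classes of adapted families.

\begin{lemma}\label{lem:countable}
The set $\Sigma$ is non-empty and countable.
\end{lemma}

\begin{proof}
Let $t\in S^1\setminus k$. By Proposition \ref{prop:field}, $E_t$ and an isomorphism $\det E_t\simeq\Lambda$ are defined over a finite extension $k(C)$ of $k(t)$. By Lemma \ref{lem:horizontal}, $\partial/\partial t$ lifts to this model. After adding an element of $k(C)$ to the lifting, it induces the constant lifting on $\Lambda$. Spreading out, we get a connection $\cM$ on $U\times C$, defined over $k$, with determinant $\Lambda\boxtimes\cO_C$.

The points of $C(\CC)\setminus C(k)$ are conjugate under $\Aut(\CC/k)$. The fibres over them are therefore conjugates of $E_t$, hence irreducible with the same exponents. We have obtained a family defined over $k$ which passes through $t$.

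There are only countably many families defined over $k$, so one of them is adapted. For the same reason, every adapted family passes through uncountably many $t$ in common with one of them, and is equivalent to it by \eqref{eq:equiv}.
\end{proof}

\begin{proposition}\label{prop:family}
There exist $m\geq1$, an adapted family $(\Gm,\sigma\mapsto\sigma^m,\cM)$ and an element $u\in S^1$ of infinite order such that:
\begin{enumerate}
\item\label{it:equivariant} $\rho_{u^m}\cM\simeq\mu_u^*\cM$;
\item\label{it:distinct} the connections $\mu_\zeta^*\cM$, for $\zeta^m=1$, are pairwise non-isomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
Take an adapted family $(C,\tau,\cM)$. By Lemma \ref{lem:countable}, the stabilizer of its class has countable index in $S^1$. It therefore contains an element $t$ of infinite order.

\subsubsection*{Step one: the base curve}
Let $K_0$, with $\CC(\tau)\subset K_0\subset\CC(C)\subset\Omega$, be the fixed field of the stabilizer of the isomorphism class of the generic fibre over $\Omega$. Let $\overline C_0\to\PP^1$ be the corresponding covering. It depends only on the class of the family. Two very general points of $C$ have the same image in $\overline C_0$ exactly when they have the same image under $\tau$ and isomorphic fibres. So $T_t$ replaces $(\overline C_0,\tau)$ by $(\overline C_0,t\tau)$.

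The finite set of branch points in $\Gm$ is thus stable under multiplication by $t$, hence empty. It follows that $K_0=\CC(\sigma)$ with $\sigma^m=\tau$.

The obstruction to descending the generic fibre to $K_0$ lies in the Brauer group of~$K_0$, which vanishes by Tsen's theorem. The derivation $\partial_\sigma$ lifts to the descended connection, since it does so over $\Omega$. We normalize the lifting by its determinant as before. We may thus assume that $C$ is open in $\Gm$, with $\tau=\sigma^m$. By the definition of $K_0$, the generic fibres of the $\mu_\zeta^*\cM$ are pairwise non-isomorphic. This gives \eqref{it:distinct}, and it persists after twisting by a rank one connection on the base.

\subsubsection*{Step two: removal of the singular fibres}
The fibre product of $t\sigma^m$ and $\sigma^m$ is the union of the graphs of the $\mu_u$ with $u^m=t$. For one such $u$, the generic fibres of $\rho_t\cM$ and $\mu_u^*\cM$ are isomorphic. They have only scalar endomorphisms. Hence, over a dense open subset of $\Gm$,
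\begin{equation}\label{eq:twist}
\rho_t\cM\simeq\mu_u^*\cM\otimes\mathcal K,
\end{equation}
where $\mathcal K$ is a rank one connection on the base. Taking determinants shows that $\mathcal K^{\otimes r}$ is trivial. By iteration, there is a similar relation for each pair $(t^l,u^l)$.

Let $b\in\Gm\setminus C$, and choose $l$ with $u^{-l}b\in C$. Since $\rho_{t^l}\cM$ is non-singular over $u^{-l}b$, the twist of $\cM$ by $(\sigma-b)^{n_b/r}$ extends as a connection across $U\times\{b\}$, for some $n_b\in\ZZ$. After twisting by $\prod_b(\sigma-b)^{n_b/r}$, we may assume that $C=\Gm$. The determinant is unchanged up to isomorphism.

Now $\mathcal K$ in \eqref{eq:twist} has trivial monodromy around every point of $\Gm$. It is therefore a Kummer connection $\sigma^{a/r}$, which is invariant under rotations. Replacing $t$ and $u$ by their $r$th powers makes it trivial. An isomorphism of connections on a dense open set extends, so we get \eqref{it:equivariant}.
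\end{proof}

\subsection{Proof of Theorem \ref{th:Hodge}}\label{subsec:proofHodge}
Let $\cM$ and $u$ be as in Proposition \ref{prop:family}, and set $t=u^m$. The direct image of $\cM$ by $\sigma\mapsto\tau=\sigma^m$ is a connection on $U\times\Gm$. It is irreducible by \ref{prop:family}\eqref{it:distinct}. Let $P$ be its minimal extension to $U\times\Af_\tau$, and set
\[
N=\Phi(P).
\]
We have $\rho_tP\simeq\mu_t^*P$ by \ref{prop:family}\eqref{it:equivariant}, so $\rho_tN\simeq N$ by Lemma \ref{lem:Fourier}.

We apply Simpson's argument \cite[Lem.\,4.1]{Sim92} to the harmonic bundle of the generic part $L$ of $N$. By (W2), it has a unitary $\nabla_h$-parallel automorphism $a$ with $a\theta a^{-1}=t\theta$. The eigenspaces of $a$ are parallel and orthogonal, and $\theta$ sends the $\nu$-eigenspace to the $t\nu$-eigenspace. Since $t$ has infinite order and $L$ is irreducible, they can be indexed by integers so that $\theta$ has degree $-1$. This is a polarized complex variation of Hodge structure. In particular $\theta$ is nilpotent, so $L$ is regular by (W1). Thus $N$ is regular and underlies a polarizable Hodge module.

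The grading shows that $\rho_vN\simeq N$ for every $v\in S^1$. By Lemma \ref{lem:Fourier} again, $\rho_vP\simeq\mu_v^*P$. Pulling back to the $\sigma$-line and using \ref{prop:family}\eqref{it:distinct}, we find a unique $\beta(v)\in S^1$ such that
\[
\beta(v)^m=v\quad\text{and}\quad\rho_v\cM\simeq\mu_{\beta(v)}^*\cM.
\]
By uniqueness, $\beta$ is a homomorphism. For $v=e^{2\pi i/m}$ we get $v=\beta(v^m)=1$. Hence $m=1$, and $\rho_v\cM\simeq\mu_v^*\cM$ for all $v\in S^1$.

Choose $v$ through which the family passes. Then $\rho_v\cM_1\simeq\cM_v\simeq\rho_vE$, so $\cM_1\simeq E$. Finally $P=\Phi^{-1}(N)$, and base change to $\tau=1$ gives $E\simeq\pi_+(N\otimes\cE^s)$.\qed

\section{First-order deformations}\label{sec:deformations}

\subsection{Extensions with adjacent weights}
For a smooth variety $Y$, let $\MT(Y)$ be the abelian category of algebraic mixed twistor $\cD$-modules whose pure subquotients are as in (W3). We use the following facts from \cite[Chaps.\,7, 11 and 14]{Moc15}.
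\begin{itemize}
\item The fibre at $\lambda=1$ is an exact faithful functor $\Xi$ to holonomic modules.
\item Each object has a finite functorial weight filtration, with semisimple graded pieces.
\item The six operations, with their adjunctions, and the twists by $\cE^g$ lift to $D^b\MT$, compatibly with $\Xi$.
\item Purity is preserved, with the usual shifts of weights, by minimal extensions, smooth inverse images, projective direct images, twists by $\cE^g$ with $g$ regular, and tensor products of smooth objects. The hard Lefschetz theorem holds.
\end{itemize}

An extension of holonomic modules is called \emph{adjacent} if it is the image under $\Xi$ of an exact sequence $0\to A\to B\to A'\to0$ in $\MT(Y)$, with $A$ pure of some weight $w-1$ and $A'$ pure of weight $w$.

\begin{lemma}\label{lem:adjacent}\mbox{}
\begin{enumerate}
\item\label{it:functor} Adjacent extensions are preserved by restriction to open sets, by minimal extension along locally closed embeddings, and by $\Phi^{-1}$.
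\item\label{it:parabolic} The class of an adjacent extension of connections is parabolic.
\item\label{it:universal} Let $L$ be an irreducible connection on $V$ with real exponents, and set $H=\Hpar(V,\End L)$. There is an adjacent extension of $H\otimes L$ by $L$ whose pull-back along any $\xi\in H$ is the self-extension of $L$ with class $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{it:functor} The case of restriction is clear. The minimal extension $\overline B$ of $B$ has no nonzero subobject or quotient supported on the boundary. So its weights lie in $\{w-1,w\}$. The subobject $W_{w-1}\overline B$ and the quotient $\overline B/W_{w-1}\overline B$ are semisimple, so they have no constituent supported on the boundary. They are therefore the minimal extensions of $A$ and $A'$.

The exact functor $\Phi^{-1}$ is composed of a smooth inverse image, an exponential twist, an open direct image and a projective direct image. On the pure objects concerned, the third functor is the minimal extension, by the proof of \eqref{eq:clean}. So $\Phi^{-1}$ lifts to an exact functor which preserves purity and shifts weights by a constant.

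\eqref{it:parabolic} By Lemma \ref{lem:par} we may shrink the variety, and so assume that $A$, $B$ and $A'$ are smooth. Tensor with the dual of $A'$ and pull back along the identity section. This gives an adjacent extension of $\cO$ by $F=\Hom(\Xi A',\Xi A)$ with the same class. By \eqref{it:functor}, it extends on a compactification to an extension of $\cO$ by $j_{!*}F$.

\eqref{it:universal} Let $\overline V$ be a compactification of $V$, and let $a$ be its map to a point. Let $\mathcal F$ be the pure object lifting $j_{!*}\End L$. We normalize degrees and weights as for local systems, so that $\mathcal F$ has weight $0$. By hard Lefschetz, $a_+\mathcal F$ is the direct sum of its shifted cohomology objects. The one in degree $1$, say $\mathcal H$, is pure of weight $1$ and lifts $H$.

The inclusion $\mathcal H[-1]\to a_+\mathcal F$ gives by adjunction a morphism $a^*\mathcal H\to\mathcal F[1]$. This defines an adjacent extension of $H\otimes\cO$ by $j_{!*}\End L$, whose class is the identity of~$H$. Restrict it to $V$, tensor with $L$ and push out along $\End L\otimes L\to L$.
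\end{proof}

\subsection{Proof of Theorem \ref{th:rigid}}
We assume that $g=0$ and keep the notation of \S\ref{subsec:proofHodge}. Thus $P$ is the minimal extension of a connection $\cM$ on $U\times\Gm$ with $\cM_v\simeq E_v$ for all $v\in S^1$. The generic part $L$ of $N=\Phi(P)$ is defined on some $V\subset U\times\Af_s$. By Lemmas \ref{lem:B1} and \ref{lem:B2}, $\cM$ has rational exponents and $L$ has quasi-unipotent monodromy at infinity.

\subsubsection*{Step one: deformations of $\cM$}
We claim that
\begin{equation}\label{eq:HparM}
\Hpar(U\times\Gm,\End\cM)=H^1(X,\CC)\cdot\id.
\end{equation}
The scalar part is $H^1(X\times\PP^1,\CC)=H^1(X,\CC)$. For the trace-free part, choose a dense open set $C\subset\Gm$ with the following two properties. The direct images of $\End^0\cM$ are connections on $C$, compatible with base change. The fibres $X\times\{c\}$, for $c\in C$, are non-characteristic for its minimal extension.

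Let $v\in C\cap S^1$. Since $H^0(U,\End^0E_v)=0$, the Leray spectral sequence embeds $H^1(U\times C,\End^0\cM)$ in $H^1(U,\End^0E_v)$. Parabolic classes go to $\Hpar(U,\End^0E_v)$, which is zero by Proposition \ref{prop:push}. This proves \eqref{eq:HparM}.

\subsubsection*{Step two: rigidity of $L$}
Let $\xi\in\Hpar(V,\End L)$. Take the extension in Lemma \ref{lem:adjacent}\eqref{it:universal}, form its minimal extension to $U\times\Af_s$, and pull back along $\xi$. We get a self-extension $N_\xi$ of $N$ which restricts to $\xi$. By Lemma \ref{lem:adjacent}\eqref{it:functor} and \eqref{it:parabolic}, the restriction of $\Phi^{-1}(N_\xi)$ to $U\times\Gm$ has a parabolic class. By \eqref{eq:HparM}, this class is $\eta\cdot\id$ for some $\eta\in H^1(X,\CC)$.

A self-extension of $P$ is the minimal extension of its restriction to $U\times\Gm$. So $\Phi^{-1}(N_\xi)$ is the tensor product of $P$ with the self-extension of $\cO_U$ of class $\eta$. By the projection formula, $N_\xi$ is obtained from $N$ in the same way. Hence $\xi=\eta_{|V}\cdot\id$.

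It follows that $\Hpar(V,\End^0L)=0$. It also follows that $H^1(X,\CC)\to H^1(\overline V,\CC)$ is onto, for any compactification $\overline V$ of $V$ mapping to $X$.

\subsubsection*{Step three: the determinant}
The local monodromies of $\det L$ have finite order, so a power of $\det L$ is the exponential of a class in $H^1(\overline V,\CC)$. By step two, there is a rank one local system $\chi$ on $X$ such that $L'=L\otimes\chi$ has finite determinant. It remains to show that $\chi$ has finite order.

By \cite[Th.\,1.1]{EG18}, $L'$ is defined over a ring of algebraic integers. Its Galois conjugates are rigid, hence underlie polarizable complex variations of Hodge structure \cite{Sim92,Moc06}. As in \cite[Th.\,5]{Sim92}, $L'$ is then a complex direct summand of a polarizable integral variation $\mathbb V$.

Let $\mathcal I$ be the intersection complex of $\mathbb V_\QQ$ on $U\times\Af_s$. On a dense open set $U'\subset U$, consider the local systems $R^i\pi_*\mathcal I$ and the local system of nearby cycles of $\mathcal I$ along $s=\infty$. They have integral lattices, and by Saito's theory they underlie graded-polarizable variations of mixed Hodge structure. Their irreducible complex constituents therefore have finite determinant \cite[4.2.8]{Del71}.

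Shrink $U'$ so that the singular locus of $N$ is finite and \'etale over it. Since $N$ is regular, the horizontal sections of $E\otimes\chi=\pi_+(N\otimes\chi\otimes\cE^s)$ over $U'$ are given by the fibrewise cohomology of $\DR(N\otimes\chi)$ relative to a half-plane near $s=\infty$ (see \cite[Chap.\,VI]{Mal91}). The exact sequence of this pair shows that the constituents of this local system are among those just considered. So $\det(E\otimes\chi)=\Lambda\otimes\chi^r$ has finite monodromy, and $\chi$ has finite order.\qed

\subsection{Proof of Theorem \ref{th:Kontsevich}}
Let $E$, defined on $U$, be the generic part of~$M$. It has rational exponents by Lemma \ref{lem:B3}. By Lemma \ref{lem:adjacent}\eqref{it:functor} and \eqref{it:universal}, every class in $\Hpar(U,\End E)$ is the restriction of a self-extension of $M$, and so is zero. The trace-free part of this statement says that $E$ is cohomologically rigid. The scalar part says that $H^1(X,\CC)=0$, and Remark \ref{rem:det} then gives the condition on $\det E$.\qed

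\appendix

\section{Proof of Lemma \ref{lem:par}}\label{app:par}
The module $Q=j_+F/j_{!*}F$ is supported on $D$. By perversity, $\mathcal H^0\DR Q=0$, and $\mathcal H^1\DR Q$ has no nonzero section supported in codimension at least two in $X$. We thus have an exact sequence
\[
0\to H^1(X,j_{!*}F)\to H^1(U,F)\to\Gamma(X,\mathcal H^1\DR Q),
\]
and vanishing in the last term can be tested at a general point of each component of~$D$. There, a general transversal curve is non-characteristic. Restricting to it identifies the stalk of $\mathcal H^1\DR Q$ with the first cohomology of $F$ on the corresponding branch. So a class is parabolic if and only if it vanishes on these branches.

Suppose that another compactification $X'$ dominates $X$. By this criterion, a class which is parabolic for $X'$ is parabolic for $X$. The converse holds because, by the decomposition theorem \cite{Moc11}, the minimal extension on $X$ is a direct summand of the direct image of that on $X'$. The same argument applies when $X'$ compactifies a smaller open set.\qed

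\section{Rationality of exponents}\label{app:rational}
We follow an idea of Brieskorn \cite{Bri70}: by the Gelfond--Schneider theorem, a number $\alpha$ is rational if both $\alpha$ and $e^{2\pi i\alpha}$ are algebraic.

We also use the Riemann--Hilbert correspondence on a fixed compactification (\cite[Chap.\,4]{Moc11}, \cite[Chap.\,12]{Sab13}). It is an equivalence between good connections and good Stokes-filtered local systems on the real blow-up of the boundary. It is compatible with determinants and with restriction to transversal subvarieties, and the graded local systems give the formal monodromy. The morphism $\DR j_!F\to\DR j_+F$ is the direct image of the inclusion of the subsheaf of rapid decay into the subsheaf of moderate growth \cite[Chap.\,5]{Moc14}.

\begin{applemma}\label{lem:B1}
In Lemma \ref{lem:real}, assume that $\det\cM$ has finite order and that the very general $\cM_c$ has rational exponents. Then $\cM$ has rational exponents.
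\end{applemma}

\begin{proof}
Choose a good compactification $Z$ for $\cM$ which maps to the completion of~$C$. Let $\alpha$ be an exponent along a boundary component, and let $\gamma\in\Aut(\CC)$.

The conjugate of $(U\times C,\cM)$ by $\gamma$ satisfies the same hypotheses. So $\gamma(\alpha)\in\RR$ by Lemma \ref{lem:real}. As $\gamma$ is arbitrary, $\alpha$ is algebraic.

Next apply $\gamma$ to the coefficients of the Stokes-filtered local system of $\cM$. This gives a connection $\cM^\gamma$ on $U\times C$, with finite determinant. A general fibre of $Z$ is transversal to the boundary strata, so $(\cM^\gamma)_c=(\cM_c)^\gamma$. For very general $c$, this connection is irreducible with rational exponents. Lemma \ref{lem:real} now gives $|\gamma(e^{2\pi i\alpha})|=1$. As $\gamma$ is arbitrary, $e^{2\pi i\alpha}$ is algebraic.
\end{proof}

\begin{applemma}\label{lem:B2}
Let $P$ be a simple holonomic module on $U\times\Af_\tau$ with full support and rational exponents. If $N=\Phi(P)$ is regular, then its generic part has quasi-unipotent monodromy at infinity.
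\end{applemma}

\begin{proof}
We follow the method of \cite{Kas76}. Let $\overline N$ be the minimal extension of $N$ to $X\times\PP^1$, and let $g$ be a nonzero local function there. We show that the $b$-functions of $\overline N$ along $g$ have rational roots.

This property is preserved by subquotients and by proper direct images. Now $\overline N$ is a subquotient of a proper direct image of a good meromorphic model of $p^*P\otimes\cE^{-\tau s}$, on which we may assume that $g$ is locally a monomial $x^{\mathbf n}$ in the boundary coordinates. After formal completion and ramification, this model is a successive extension of rank one modules. These are generated by sections $e=x^{\boldsymbol\alpha}\exp(\fa)$, where the $\alpha_i$ are rational, and either $\fa=0$ or $\fa$ is a unit times $x^{-\mathbf m}$ with $\mathbf m\geq0$ nonzero. We set $\mathbf m=0$ in the first case.

If $m_i>0$, then $x_i\partial_i\fa$ is a unit times $x^{-\mathbf m}$. By induction, $\cD[\nu]g^{\nu+1}e$ contains $\cO[x^{-\mathbf m}]g^{\nu+1}e$. Applying the operators $(\partial_i-\partial_i\fa)^{n_i}$ for the indices with $m_i=0$, we obtain
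\[
\prod_{i\,:\,m_i=0}\ \prod_{l=1}^{n_i}(\alpha_i+n_i\nu+l)\cdot g^\nu e\in\cD[\nu]g^{\nu+1}e.
\]
The roots are thus rational.

Consequently all nearby cycles of $\overline N$ are quasi-unipotent. So the monodromy of the generic part is quasi-unipotent around every divisor of the normalization of the support of $\overline N$. By Kashiwara's theorem \cite{Kas81}, quasi-unipotence in codimension one on a normal variety implies quasi-unipotence along every branch.
\end{proof}

\begin{applemma}\label{lem:B3}
A simple holonomic module $M$ on a smooth variety $Y$, with $\Ext^1(M,M)=0$, has rational exponents.
\end{applemma}

\begin{proof}
Write $M=\iota_{!*}E$, with $\iota:U\hookrightarrow Y$ and $U$ affine. Choose a good compactification of $U$ which maps to a compactification of $Y$. Let $\alpha$ be an exponent along a boundary component, and let $\delta$ be any derivation of $\CC$. It suffices to prove that $\delta$ kills $\alpha$ and $e^{2\pi i\alpha}$.

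Extend scalars in $(Y,M)$ by \eqref{eq:eps}. We get a relative $\cD$-module, flat over the dual numbers, on a smooth lifting of $Y$. Relative $\cD$-modules are crystals, so their category does not depend on the lifting. We thus obtain a self-extension of $M$, which splits by assumption. On a branch of $U$, its class is represented by the forms $\rd(\delta\fa)+\delta(A)\rd z/z$, as in Lemma \ref{lem:horizontal}. Project to a block with exponent $\alpha$ and take the residue of the trace. This gives $\delta(\alpha)=0$.

Now extend the coefficients of the Stokes-filtered local system of $E$ by \eqref{eq:eps}. This gives a self-extension $\widetilde E$ of $E$, which deforms the eigenvalue $\nu=e^{2\pi i\alpha}$ of the formal monodromy to $\nu+\varepsilon\delta(\nu)$. By the description recalled above, the morphism $\DR\iota_!E\to\DR\iota_+E$ commutes with this flat extension of coefficients, and so does its image. Hence $\DR\iota_{!*}\widetilde E$ is a self-extension of $\DR M$. As $\DR$ is exact and faithful on holonomic modules, $\iota_{!*}\widetilde E$ is a self-extension of $M$. It splits, so $\widetilde E$ splits and $\delta(\nu)=0$.
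\end{proof}

\begin{thebibliography}{Moc21}

\bibitem[Ari10]{Ari10} D.~Arinkin, \emph{Rigid irregular connections on $\PP^1$}, Compos. Math. \textbf{146} (2010).

\bibitem[BE04]{BE04} S.~Bloch and H.~Esnault, \emph{Local Fourier transforms and rigidity for $\cD$-modules}, Asian J. Math. \textbf{8} (2004).

\bibitem[Bri70]{Bri70} E.~Brieskorn, \emph{Die Monodromie der isolierten Singularit\"aten von Hyperfl\"achen}, Manuscripta Math. \textbf{2} (1970).

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[EG18]{EG18} H.~Esnault and M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. \textbf{24} (2018).

\bibitem[ESY17]{ESY17} H.~Esnault, C.~Sabbah and J.-D.~Yu, \emph{$E_1$-degeneration of the irregular Hodge filtration} (with an appendix by M.~Saito), J. reine angew. Math. \textbf{729} (2017).

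\bibitem[Ham26]{Ham26} P.~Hammer, \emph{Examples of rigid twistor $\cD$-modules}, arXiv:2610.38751.

\bibitem[HS07]{HS07} C.~Hertling and C.~Sevenheck, \emph{Nilpotent orbits of a generalization of Hodge structures}, J. reine angew. Math. \textbf{609} (2007).

\bibitem[Kas76]{Kas76} M.~Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. \textbf{38} (1976).

\bibitem[Kas81]{Kas81} M.~Kashiwara, \emph{Quasi-unipotent constructible sheaves}, J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{28} (1981).

\bibitem[Kat96]{Kat96} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton University Press, 1996.

\bibitem[Ked11]{Ked11} K.~Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[Kon09]{Kon09} M.~Kontsevich, \emph{Holonomic $\cD$-modules and positive characteristic}, Japan. J. Math. \textbf{4} (2009), arXiv:1010.2908.

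\bibitem[KS11]{KS11} M.~Kontsevich and Y.~Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. \textbf{5} (2011).

\bibitem[Mal91]{Mal91} B.~Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Progress in Math. 96, Birkh\"auser, 1991.

\bibitem[Moc06]{Moc06} T.~Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque \textbf{309} (2006).

\bibitem[Moc11]{Moc11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Moc14]{Moc14} T.~Mochizuki, \emph{Holonomic $\cD$-modules with Betti structure}, M\'em. Soc. Math. France \textbf{138--139} (2014).

\bibitem[Moc15]{Moc15} T.~Mochizuki, \emph{Mixed twistor $\cD$-modules}, Lecture Notes in Math. 2125, Springer, 2015.

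\bibitem[Moc21]{Moc21} T.~Mochizuki, \emph{Rescalability of integrable mixed twistor $D$-modules}, arXiv:2108.03843.

\bibitem[Sab13]{Sab13} C.~Sabbah, \emph{Introduction to Stokes structures}, Lecture Notes in Math. 2060, Springer, 2013.

\bibitem[Sab18]{Sab18} C.~Sabbah, \emph{Irregular Hodge theory} (with the collaboration of J.-D.~Yu), M\'em. Soc. Math. France \textbf{156} (2018).

\bibitem[Sab22]{Sab22} C.~Sabbah, \emph{Remarks on rigid irreducible meromorphic connections on the projective line}, arXiv:2212.07746.

\bibitem[SS]{SS} C.~Sabbah and C.~Schnell, \emph{The MHM project}, book in preparation.

\bibitem[SY15]{SY15} C.~Sabbah and J.-D.~Yu, \emph{On the irregular Hodge filtration of exponentially twisted mixed Hodge modules}, Forum Math. Sigma \textbf{3} (2015).

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

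\end{thebibliography}
\end{document}
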